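\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}\newcommand{\Pb}{\mathbb P}
\newcommand{\eps}{\epsilon}\newcommand{\pd}{\partial}\newcommand{\fm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}\newcommand{\cM}{\mathcal M}\newcommand{\cG}{\mathcal G}
\newcommand{\sH}{\mathsf H}\newcommand{\sK}{\mathsf K}\newcommand{\sT}{\mathsf T}
\newcommand{\sP}{\mathsf P}\newcommand{\sV}{\mathsf V}\newcommand{\ff}{\mathsf f}
\newcommand{\Ric}{\mathrm{Ric}}\newcommand{\tr}{\operatorname{tr}}\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Loc}{\operatorname{Loc}}\newcommand{\dv}{\operatorname{div}}
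\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{The Nonlinear Sigma Model and the Ricci Flow Beyond Perturbation Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the Ricci flow from the two-dimensional nonlinear sigma model nonperturbatively, without assuming any symmetry of the target. For every closed Riemannian manifold of positive Ricci curvature, we show that a single-site potential of order $\hbar$ can be chosen so that the nearest neighbor lattice model stays critical up to distances $e^{4\pi T/\hbar}$, where $T>0$ depends only on the target. In this range, the effective action at distance $e^{4\pi t/\hbar}$ is the sigma model action of the Ricci flow at time $t$. As $\hbar\to0$, the correlation functions of the lattice field converge to those of a branching Brownian motion on the Ricci flow. The potential contains an unbounded number of relevant couplings, with no gap separating them from the irrelevant ones. We tune it by a monotonicity estimate that uses the sign of the Ricci curvature.
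\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two-dimensional nonlinear sigma models are quantum field theories whose coupling constant is a Riemannian metric. Polyakov \cite{Pol} computed how this coupling runs when the target is a round sphere. Friedan \cite{Fr} found that for a general target it runs, to leading order, by what is now called the Ricci flow \cite{Ham}. Friedan's computation was made rigorous by Nguyen \cite{Ng}, whose paper is our starting point, and in other frameworks in \cite{GW,CDDR}. These are theorems about formal power series in $\hbar$. They identify the vector field that generates the Ricci flow. However, the metric changes by a finite amount only over a ratio of length scales $e^{c/\hbar}$, and over such a range every order of perturbation theory contributes. This paper shows that an actual probability measure, with a nearest neighbor action, follows the Ricci flow over such a range.

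We first fix the model. Let $(X,g)$ be a closed connected manifold of dimension $n$, isometrically embedded in a Euclidean space. Given a function $V$ on $X$, the lattice sigma model is the probability measure on maps $\phi:(\Z/L\Z)^2\to X$ given by
\begin{equation}\label{model}
\frac1Z\exp\Big(-\frac1{2\hbar}\sum_{x\sim x'}|\phi_x-\phi_{x'}|^2-\sum_xV(\phi_x)\Big)\prod_x d\vol_g(\phi_x).
\end{equation}
For the unit sphere and $V=0$ this is the $O(n+1)$-model. In general the potential cannot be dispensed with. Fluctuations generate a potential whenever symmetry does not forbid one, and it is amplified by the square of the length scale. Thus $V$ must be tuned, just as the mass is tuned in a critical $\phi^4$ theory, except that here an entire function must be adjusted, to an accuracy exponentially small in $1/\hbar$.

Let $g(t)$ solve $\pd_tg=-2\Ric$ with $g(0)=g$. By a \emph{Brownian motion of the Ricci flow} we mean the diffusion with generator $\Delta_{g(t)}$, run in the direction of decreasing $t$. Its law solves the conjugate heat equation of \cite{Per}. Our results are as follows.

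\begin{Theorem}\label{Main1}
Suppose $\Ric(g(t))\ge0$ for all small $t\geq 0$; for instance, suppose $\Ric(g)>0$. Then there is $T>0$ and, for each small $\hbar$, there are an integer $L$ and a potential $V$ with
$$\frac{\hbar}{4\pi}\log L\to T,\qquad \|V\|_{C^2}\le C\hbar,$$
such that the following holds. Let $x_1,\dots,x_k$ be sites, depending on $\hbar$, with $\frac{\hbar}{4\pi}\log(1+|x_a-x_b|)\to t_{ab}$. Then under \eqref{model}, $(\phi_{x_1},\dots,\phi_{x_k})$ converges in law to $(Z_1(0),\dots,Z_k(0))$. Here the $Z_a$ form a branching Brownian motion of the Ricci flow: they start at time $T$ from a common point, distributed according to the normalized volume of $g(T)$, and $Z_a,Z_b$ coincide for $t\ge t_{ab}$ and are driven by independent noises for $t<t_{ab}$.
\end{Theorem}

In particular, if $\frac{\hbar}{4\pi}\log(1+|x-x'|)\to t$, then
\begin{equation}\label{twopoint}
\E\big[f_1(\phi_x)f_2(\phi_{x'})\big]\longrightarrow\int_Xu_1(t)u_2(t)\,d\nu_t,
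\end{equation}
where $\pd_tu_a=\Delta_{g(t)}u_a$, $u_a(0)=f_a$, and $\nu_t$ is the law of $Z_1(t)$. The $t$-derivative of the right side is $-2\int\langle du_1,du_2\rangle_{g(t)}d\nu_t$, so the running metric is visible in the two-point function of the bare field. For the unit sphere, summing \eqref{twopoint} over the coordinate functions gives Polyakov's expression $(1-2(n-1)t)^{n/(n-1)}$.

Behind Theorem \ref{Main1} is a statement about the renormalization group itself. In Section \ref{S2} we define block spins $\phi^j$, which are $X$-valued fields on lattices of spacing $\ell^j$, and lattice Dirichlet energies $\sK_j[g]$ discretizing $\frac12\int|d\phi|_g^2$. We write $\varrho_x$ for the size of the lattice gradient near $x$, and $\cD$ for the set of fields with gradient below a fixed threshold.

\begin{Theorem}\label{Main2}
In the setting of Theorem \ref{Main1}, let $t_j=\frac{\hbar}{4\pi}\log\ell^j\le T$. The law of $\phi^j$ is within $e^{-c/\hbar}$ in total variation of a probability measure on $\cD$ with density proportional to $e^{-S_j}$ with respect to $\prod_x\vol_{g(t_j)}$, where
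$$\Big|S_j-\frac1\hbar\sK_j[g(t_j)]\Big|\le C\sum_x\big(\hbar+\hbar^{-1}\varrho_x^3\big).$$
\end{Theorem}

Since $\varrho_x$ is typically of order $\hbar^{1/2}$, the main term is of order one per site and the error is of order $\hbar^{1/2}$. Thus Theorem \ref{Main2} is the nonperturbative form of \cite[Theorem 2]{Ng}.

The nonperturbative results on the renormalization group of sigma models that we know of concern round spheres or compact groups, for which the Ricci flow is an ordinary differential equation for the size of the target. Gaw\k{e}dzki and Kupiainen \cite{GK2} constructed the hierarchical $O(N)$-model, and the classical variational problem for a block spin step is treated in \cite{Gos,DST}. Very recently, exponential decay has been proved for the $O(N)$-models \cite{OA1,DHY} and a massive continuum limit has been constructed for $N=3$ \cite{OA2}. For spheres these works reach much longer distances than we do. For general metrics we are not aware of an earlier nonperturbative derivation of the flow. Even the low temperature behavior of a slightly deformed metric on $S^2$ is listed as open in \cite{GM}. (The model there has no tuned potential, and we do not settle that question.)

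Our proof borrows several known ideas. Block spins with background fields go back to Ba\l aban \cite{Bal}, and the contraction of irrelevant terms by Taylor expansion to \cite{GK1}; see also \cite{Bry}. The covariance estimates and volume independent Laplace expansions are in the style of \cite{HS,Sj}. The new difficulty is the potential. An eigenfunction of $-\Delta_{g(t)}$ with eigenvalue $\lambda$ is multiplied in one step by $\ell^{2-\hbar\lambda/4\pi}$. So there are about $\hbar^{-n/2}$ relevant directions, there is no spectral gap at $\lambda=8\pi/\hbar$, and eigenvalues cross this threshold as the metric flows. The usual stable manifold theorem does not apply. When $\Ric\ge0$ the crossings go only from relevant to irrelevant, and we exploit this through a Carleman type estimate, akin to the convexity method of \cite{AN}. The estimate loses powers of $\hbar$, which we recover by first solving the flow to high order in perturbation theory.

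Our theorems have two limitations. First, $T$ is small, and we do not reach the first singularity of the flow. Smallness of $T$ is used to absorb errors in Section \ref{S5} and to ensure that no large field occurs anywhere in the box. Second, we assume a sign for the Ricci curvature, the one corresponding to asymptotic freedom. This is used only in Lemma \ref{tuning}. We suspect that it is not merely technical, since a mode which becomes relevant late in the flow is hard to control from the lattice scale, but we do not prove this.

The paper is organized as follows. Section \ref{S2} sets up block spins and local functionals, and Section \ref{S3} studies one renormalization step. Section \ref{S4} constructs an approximate trajectory, which is where the Ricci tensor appears. Section \ref{S5} tunes the potential to obtain an exact trajectory of a small field renormalization group. Section \ref{S6} removes the small field restriction and proves the theorems. The appendices contain the estimates for log-concave measures and a division lemma.

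\section{Block Spin Geometry}\label{S2}

\subsection{Conventions}

Dilating $X$ by $\kappa^{-1}$ and multiplying $\hbar$ and $t$ by $\kappa^{-2}$ changes neither \eqref{model} nor the theorems. We assume that this has been done, with $\kappa$ small. The second fundamental form is then $O(\kappa)$, and for $t\le1$ the metrics $g(t)$ are smoothly close to $g$, are nearly flat on balls of radius $\kappa^{-1/2}$, and have $\Ric\ge0$.

The parameters are chosen in the following order: a loop order $m_0$ and a number of derivatives $k_0$, depending only on $n$; a large odd integer $\ell$; then $\kappa$; then $T\le1$; then $\hbar$. Constants $C_0,c_0$ depend only on $n,m_0,k_0$ and the undilated target. Constants $C,c$ may also depend on $\ell$. From Section \ref{S3.2} on they may depend on $\kappa$ too, but never on $T$, $\hbar$ or the scale. A quantity is \emph{small} if, for fixed $\ell$, it tends to zero with $\kappa$, uniformly in the scale. Some constructions lose a fixed number of derivatives. This happens a bounded number of times, never once per scale, and $k_0$ exceeds the total. Put
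$$\eps=\hbar^{1/2},\quad \tau=\frac{\hbar\log\ell}{4\pi},\quad t_j=j\tau,\quad N=\lfloor T/\tau\rfloor,\quad M=4\lceil\hbar^{-1/100}\rceil,\quad L=M\ell^N.$$
Then $\hbar N\le CT$. The level $j$ lattice is the torus of side $M\ell^{N-j}$, with unit spacing. In one step we call $\phi$ the fine field and $\Phi$ the coarse field, with sites $x,z$ and $y$ respectively. The block $\square$ consists of the $\ell^2$ fine sites nearest the origin. We write $\langle z\rangle=1+|z|$.

\subsection{The Gaussian Model}

Fix a radial function $0\le\hat q\le1$ of Gevrey class $3/2$, equal to $1$ for $|P|\le\frac12$ and to $0$ for $|P|\ge1$. Let $q$ be the function on $\Z^2$ with Fourier transform $\hat q(\ell P)$, and let $(Qv)_y=\sum_xq(\ell y-x)v_x$. Let $\omega(P)=4\sum_\mu\sin^2(P_\mu/2)$ and $\omega_j(P)=\ell^{2j}\omega(P/\ell^j)$. Starting from $\Omega_0=\omega$, define convolution operators $\Omega_j$ by
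$$\langle u,\Omega_{j+1}u\rangle=\min_v\big(\langle v,\Omega_jv\rangle+|u-Qv|^2\big).$$
Call the minimizer $\cA_ju$, and put $\sH_j=\Omega_j+Q^*Q$ and $a_j=\cA_0\cdots\cA_{j-1}$, with $a_0=1$. The support of $\hat q$ excludes aliasing. Hence $\sH_j$ is the convolution with symbol $\Omega_j(P)+\ell^{-2}\hat q(\ell P)^2\ge c$, and $\cA_j$, $a_j$ send $e^{iPy}$ to $\hat\cA_j(P)e^{iPx/\ell}$, $\hat a_j(P)e^{iPx/\ell^j}$. By induction, for $j\ge1$ and $n_j=1+\hat q^2\sum_{0<i<j}\ell^{-2i}$,
\begin{equation}\label{symbols}
\Omega_j=\frac{\omega_j}{\hat q^2+n_j\omega_j},\qquad \hat a_j=\frac{\hat q}{\hat q^2+n_j\omega_j},\qquad \hat\cA_{j-1}=\frac{\hat q}{\hat q^2+\ell^2\Omega_{j-1}(P/\ell)}.
\end{equation}
These symbols are Gevrey uniformly in $j$ and $\ell$. Thus $\Omega_j=|P|^2+O(|P|^4)$, $\Omega_j\ge c_0\omega$, and the kernel of $\Omega_j$ is bounded by $C_0e^{-c_0|z|^{2/3}}$. Also $\cA_j$ reproduces affine functions, and its kernel extends smoothly to $x\in\R^2$ with
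\begin{equation}\label{Akernel}
|\pd_x^k\cA_j(x,y)|\le C_0\ell^{-k}e^{-c_0|x/\ell-y|^{2/3}}.
\end{equation}
The same holds for $a_j$, with $\ell^j$ in place of $\ell$.

The Gaussian field $\zeta$ with covariance $\sH_j^{-1}$ is stationary. Its variance is at most $C_0\log\ell$ and its increments along edges have variance at most $C_0$. The field $a_j\zeta$ is stationary as well, and its variance $c_j$ satisfies
\begin{equation}\label{cj}
c_j=c_\infty+O(\ell^{-2j}),\qquad c_\infty=\frac{\log\ell}{2\pi}.
\end{equation}
Indeed, \eqref{symbols} gives the rate of convergence. The limit is identified by noting that $c_0+\dots+c_{j-1}$ is the integral of $(\omega_j+\hat q^2/n_j)^{-1}/4\pi^2$ over $[-\pi\ell^j,\pi\ell^j]^2$. On our tori, all these kernels change by $O(e^{-\sqrt M})=O(\hbar^\infty)$.

\subsection{Local Functionals}

A sequence of metrics $g_0=g,g_1,\dots,g_N$ is \emph{admissible} if $g_j-g(t_j)=O(\hbar)$ in $C^k$, with $k$ as large as needed. Objects at level $j$ are built from $g_j$, while norms are measured with $g$. Let $\sigma(p,p')=\frac12d(p,p')^2$ for $d\le c_0/\kappa$, cut off smoothly to a constant inside the injectivity radius. Put $\lambda_p(p')=-\nabla_p\sigma(p,p')$, which equals $\exp_p^{-1}p'$ near the diagonal. For an edge $e=(x,x')$ let $\nabla_e\phi=\lambda_{\phi_x}(\phi_{x'})$, and set
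$$\varrho_x=\sup_e\langle e-x\rangle^{-2}|\nabla_e\phi|,\qquad \sK_j[g]=-\frac12\sum_{x,z}\Omega_j(z)\,\sigma_g(\phi_x,\phi_{x+z}).$$
Let $\cD_a$ be the set of fields whose values at neighboring sites are at distance less than $a$, and let $\cD=\cD_1$.

A \emph{density} $F$ is a function on $\cD$ attached to the origin; on $\Z^2$ we require continuity in the product topology. Its translates are $F_x$, and $\Sigma F=\sum_xF_x$. Scalar densities are taken invariant under the symmetries of the square. On $\Z^2$ an action such as $\sK_j$ is understood through its gradient, and fields on a torus are regarded as periodic fields. For $\mathbf z=(z_1,\dots,z_k)$ write $\pd_{\mathbf z}$ for the covariant derivative in $\phi_{z_1},\dots,\phi_{z_k}$, and $|\mathbf z|=\max|z_i|$. The $C^k$ norm of a density is the supremum of $e^{\sqrt{|\mathbf z|}}|\pd_{\mathbf z}F|$ over derivatives of order at most $k$. Let $\fm^d$ be the space of densities of the form
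$$F=\sum_{\mathbf e=(e_1,\dots,e_d)}F_{\mathbf e}(\phi)\big(\nabla_{e_1}\phi,\dots,\nabla_{e_d}\phi\big).$$
Its norm is the infimum over representations of $\sup e^{\sqrt{\max(|\mathbf e|,|\mathbf z|)}}|\pd_{\mathbf z}F_{\mathbf e}|$, again with at most $k$ derivatives.

Within one step, place the coarse site $y$ at $\ell y$. A family of functions or kernels is \emph{quasi-local} if it and its derivatives are bounded by $Ce^{-c_0\sqrt D}$, where $D$ is the diameter, in fine units, of the set of all sites involved. The point is that $c_0$ is independent of $\ell$. This class is stable under products, compositions, summation over sites and, by Lemma \ref{CT}, inversion. We perform a bounded number of these operations in each step. So for $\ell$ large, a quasi-local function of the coarse field has derivatives bounded by $Ce^{-8\sqrt{|\mathbf y|}}$. We say that a density has \emph{spare decay} if it has such a bound with exponent at least $2$.

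\begin{Lemma}\label{division}
Let $F$ be a density on $\cD_{2a}$ with spare decay, whose derivatives of order less than $d$ vanish at constant fields. Then $F\in\fm^d$ on $\cD_a$, with a bound that loses $d+1$ derivatives.
\end{Lemma}

The proof is in Appendix \ref{AppB}. It uses the map $\pi_r$ of the lattice to the box $[-r,r]^2$ that acts on each coordinate by $z\mapsto\operatorname{sgn}(z)\min(|z|,r)$. On a torus of side $M'\ge4r$ we also include $M'/2-|z|$ in the minimum. The map $\phi\mapsto\phi\circ\pi_r$ preserves $\cD_a$ and does not increase $\varrho_0$.

We use two geometric facts repeatedly. First, in normal coordinates $\exp$ and $\lambda$ are affine up to cubic terms. Second, a quasi-local expression built from $\sigma$, $\exp$ and the Gaussian kernels differs from its flat counterpart by a small quasi-local term, when tangent spaces at different sites are identified by orthogonal projection in the ambient space. This is because sites within distance $\kappa^{-1/2}$ of each other take values in a nearly flat ball, and the remaining terms are small by decay.

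\subsection{Block Spins}

Let $\phi^0$ have law \eqref{model}. Given $\phi=\phi^j$, define $\Phi=\phi^{j+1}$ by
\begin{equation}\label{block}
\Phi_y=\exp_{b_y}(\eps\eta_y),\qquad b_y=\exp_{\phi_{\ell y}}\Big(\sum_xq(\ell y-x)\lambda_{\phi_{\ell y}}(\phi_x)\Big),
\end{equation}
where the $\eta_y$ are independent standard Gaussian vectors in $T_{b_y}X$. On the event that all $|\eps\eta_y|\le c_0/\kappa$, the conditional density of $\Phi$ with respect to $\prod\vol_{g_{j+1}}$ is a constant times
$$e^{-\sT/\hbar-J},\qquad \sT=\sum_y\sigma(b_y,\Phi_y),\qquad J=J^0+\hbar J^1.$$
Here $J^0$ is the logarithmic Jacobian of the exponential maps, whose $y$th term is $O(d(b_y,\Phi_y)^2)$. The term $J^1$ is a bounded potential in $\Phi$ that accounts for the change from $\vol_{g_j}$ to $\vol_{g_{j+1}}$.

\section{Regularization and Renormalization}\label{S3}

\subsection{The Classical Step}

Let $A_0=\frac12\sum_{x\sim x'}|\phi_x-\phi_{x'}|^2$. Given $A_j$, let $\bar\phi=\bar\phi(\Phi)$ be the critical point of $A_j+\sT(\Phi,\cdot)$ constructed below, and define
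\begin{equation}\label{classical}
\bar A_j(\Phi)=A_j(\bar\phi)+\sT(\Phi,\bar\phi),\qquad A_{j+1}=\bar A_j+\sK_{j+1}[g_{j+1}]-\sK_{j+1}[g_j].
\end{equation}
Write $\cL^0_jF(\Phi)=\sum_{x\in\square}F_x(\bar\phi)$. When we speak of Lipschitz dependence on an admissible sequence, we use the norm $\sup_j(\|\delta g_j\|+\hbar^{-1}\|\delta g_{j+1}-\delta g_j\|)$ and allow a loss of derivatives.

\begin{Proposition}\label{PropCl}
For any admissible sequence the following hold, uniformly in $j$.
\begin{enumerate}
\item The gradient $r_j=\pd_0(A_j-\sK_j[g_j])$ is a small element of $\fm^3$.
\item The field $\bar\phi$ is quasi-local on $\cD_8$, and it differs by a small element of $\fm^3$ from $\hat\phi_x=\exp_{\Phi_y}(\cA_j\lambda_{\Phi_y}(\Phi))_x$, $x\in\ell y+\square$. Each $\nabla_e\bar\phi$ lies in $\fm^1$, with norm at most $C_0/\ell$ about the block containing $e$. In particular $\varrho_x(\bar\phi)\le C_0\varrho_y(\Phi)/\ell$ and $d(\bar\phi_x,\Phi_y)\le C_0\varrho_y(\Phi)$.
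\item The operator $\cL^0_j$ has norm at most $C_0/\ell$ on $\fm^3$.
\item On a torus, $|A_j-\sK_j[g_j]|$ is at most a small multiple of $\sum_x\varrho_x^3$.
\end{enumerate}
The objects $r_j$ and $\bar\phi$ are Lipschitz functions of the sequence of metrics.
\end{Proposition}

\begin{proof}
Parts (1) and (4) hold for $j=0$ because $|p-p'|^2=d(p,p')^2+O(\kappa^2d^4)$. Assume them at level $j$. By \eqref{Akernel}, $\hat\phi\in\cD_{1/8}$. On the set of fields $\exp_{\hat\phi}\xi$ with all $|\xi_x|\le\frac13$, which lies in $\cD$, the Hessian of $A_j+\sT$ is $\sH_j$ plus a small quasi-local matrix. Since $\sH_j\ge c$ on functions with values in the ambient space, this Hessian is uniformly positive, and by Lemma \ref{CT} it has a quasi-local inverse. The gradient at $\xi=0$ is small. The contraction principle in the supremum norm gives a unique critical point $\xi$. Differentiating its equation shows that $\xi$ is small and quasi-local, with as many derivatives as $r_j$.

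We must factor $\xi$ without losing derivatives. Write the gradient of $\sK_j+\sT$ at $\exp_{\hat\phi}\xi$ as $\mathsf e+\bar\sH\xi$, and write $\nabla\bar\phi=\nabla\hat\phi+\Theta\xi$ after parallel transport. Here $\bar\sH$ and $\Theta$ are explicit quasi-local functions of $(\Phi,\xi)$, and $\bar\sH-\sH_j$ is small. The explicit term $\mathsf e$ vanishes for a flat target and has no Taylor terms of degree less than three, so it is a small element of $\fm^3$ by Lemma \ref{division}. Likewise $\nabla\hat\phi\in\fm^1$, with norm $C_0/\ell$ by \eqref{Akernel}. The equation for $\xi$ is
\begin{equation}\label{crit}
\bar\sH\xi=-\mathsf e-r_j(\bar\phi).
\end{equation}
In the representation of $r_j(\bar\phi)$, replace one of the three factors $\nabla\bar\phi$ by $\nabla\hat\phi+\Theta\xi$. Then \eqref{crit} becomes a linear equation for $\xi$, whose matrix is a small perturbation of $\bar\sH$ and whose right side is small in $\fm^1$. So $\xi$ is small in $\fm^1$, and $\nabla\bar\phi$ has the stated bound. Now $\pd\bar\phi-\cA_j$ and the higher derivatives of $\bar\phi$ are small. Substituting $\bar\phi$ into any $F\in\fm^3$ therefore gives an element of $\fm^3$ of norm at most $C_0\ell^{-3}\|F\|$. Summing over $\square$ proves (3), and taking $F=r_j$ in \eqref{crit} completes (2).

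The gradient of $\bar A_j$ is $\pd_\Phi\sT(\Phi,\bar\phi)$. Expand it in $\xi$ in the same way and use $Q\sH_j^{-1}=\cA_j^*$. This gives $r_{j+1}=\cA_j^*r_j(\bar\phi)$ up to a small element of $\fm^3$ and a small multiple of $\|r_j\|$. Hence $\|r_{j+1}\|\le\frac12\|r_j\|+(\text{small})$, which proves (1).

For (4), we have
$$A_{j+1}-\sK_{j+1}[g_{j+1}]=(A_j-\sK_j[g_j])(\bar\phi)+\big(\sK_j[g_j](\bar\phi)+\sT-\sK_{j+1}[g_j]\big).$$
The bound on the first term contracts by $C_0/\ell$, by (2). In the second, the contribution of each block to $\sK_j(\bar\phi)+\sT$ equals its flat version up to a small multiple of $\varrho^3$. The flat version is a combination of squared distances between coarse spins, and these sum over blocks to $\sK_{j+1}$. This proves (4). Finally, for the Lipschitz bound, let the metrics depend linearly on a parameter and count derivatives in that parameter in all the norms above.
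\end{proof}

\subsection{The Quantum Step}\label{S3.2}

Fix a smooth convex function $u_*$ that vanishes on $[0,\frac1{64}]$, equals $(\frac1{16}-s)^{-1}$ just below $s=\frac1{16}$, and is infinite beyond. Put $U=\sum_xu_*(d(\phi_x,\bar\phi_x)^2)$. The \emph{small field renormalization group} is the map
\begin{equation}\label{RG}
e^{-\cR_jS(\Phi)}=\int e^{-S(\phi)-\sT/\hbar-J-U}\prod_xd\vol_{g_j}(\phi_x),\qquad \Phi\in\cD_8.
\end{equation}
The integrand is supported in $\cD$. Let $\mu_\Phi$ be the corresponding probability measure. The derivative of $\cR_j$ acts on densities by $\cL_jF=\sum_{x\in\square}\mu_\Phi(F_x)$. We ignore additive constants in actions.

Let $\tn F$ be the supremum of $\eps^k|\pd_{\mathbf z}F|e^{\sqrt{|\mathbf z|}}$ over derivatives of order $k\le2$. An action is \emph{regular} if
$$S=\frac1\hbar A_j+\Sigma\Big(\sum_{m=1}^{m_0}\hbar^{m-1}B^{(m)}+R\Big),$$
where the $B^{(m)}$ are bounded quasi-local densities, $B^{(1)}\in\fm^2$, and $\tn R\le\hbar$. For $p\in X$ put
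$$w=1+\varrho_0/\eps,\qquad D_p=\big(w+d(\phi_0,p)/\eps\big)^n.$$
A \emph{weight} is a function $w^a$ or $w^aD_p$ with $0\le a\le31$. Write $\phi=\exp_{\bar\phi}(\eps\zeta)$ and $\bar\zeta_x=1+\sup_z\langle z-x\rangle^{-2}|\zeta_z|$. By Proposition \ref{PropCl}(2), for $x\in\square$,
\begin{equation}\label{wrec}
w_x(\phi)\le C_0w(\Phi)/\ell+C\bar\zeta_x,\qquad d(\phi_x,\Phi_0)/\eps\le C_0w(\Phi)+\bar\zeta_x.
\end{equation}

\begin{Lemma}\label{smoothing}
Let $S$ be regular.
\begin{enumerate}
\item We have $\mu_\Phi(e^{c|\zeta_x|^2})\le C$.
\item Suppose $|F|\le W$ and $\eps|\pd_zF|\le W'e^{-\sqrt{|z|}}$ for weights $W\le W'$. Then $|\cL_jF|\le CW$, and for $1\le k\le n+20$,
$$\eps^k|\pd_{\mathbf y}\cL_jF|\le C\sqrt{WW'}\,e^{-4\sqrt{|\mathbf y|}}.$$
\item Indicating the dependence on $R$, we have $\tn{\cL_j^RF-\cL_j^{R'}F}\le C\tn{R-R'}\,\tn F$.
\end{enumerate}
\end{Lemma}

\begin{proof}
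In the variables $\zeta$, the Hessian of the exponent of \eqref{RG}, apart from $U$, is $\sH_j$ plus a small quasi-local matrix, and its gradient at $0$ is bounded. So Lemma \ref{logconcave} applies and gives (1). By \eqref{wrec}, every $L^p(\mu_\Phi)$ norm of a weight is bounded by a multiple of its value at $\Phi$.

Differentiate in $\Phi$ at fixed $\phi$. Then $\eps^k\pd_{\mathbf y}\mu_\Phi(F_x)$ is a sum of joint cumulants of $F_x$ with the variables $\eps^{|\mathbf y'|_\#}\pd_{\mathbf y'}(\sT/\hbar+J+U)$, where $\mathbf y'$ runs over the parts of a partition of $\mathbf y$ and $|\mathbf y'|_\#$ is the length of $\mathbf y'$. These variables have $\zeta$-gradients that are quasi-local and bounded in every $L^p$. So each cumulant is at most $CW$ by H\"older's inequality, and at most $CW'e^{-8\sqrt{|\mathbf y|}}$ by Lemma \ref{logconcave}(2). The geometric mean gives (2). For (3), differentiate along the segment from $R$ to $R'$. This inserts $(R-R')_z$ into each cumulant, and the sum over $z$ converges by the same decay.
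\end{proof}

Let $\sH(\Phi)$ be the Hessian of $A_j+\sT$ at $\bar\phi$.

\begin{Lemma}\label{loops}
If $S$ is regular with $R=0$, then
$$\cR_jS=\frac1\hbar\bar A_j+\Sigma\Big(\sum_{m=1}^{m_0}\hbar^{m-1}\big(\cL^0_jB^{(m)}+s^{(m)}\big)+s'\Big),\qquad\tn{s'}\le C\hbar^{m_0/4}.$$
Here $s^{(m)}$ is a bounded quasi-local density on $\Z^2$. It depends only on the metrics and on $B^{(1)},\dots,B^{(m-1)}$, in a Lipschitz way with loss of derivatives. Moreover
\begin{equation}\label{s1}
s^{(1)}=\frac12\sum_{x\in\square}\tr(\log\sH(\Phi))_{xx}+J^0_0(\Phi,\bar\phi).
\end{equation}
\end{Lemma}

\begin{proof}
Factor out the value of the integrand at $\zeta=0$. The remaining exponent, including the volume density, is $H_\eps+U$ with $H_\eps=\frac12\langle\zeta,\sH(\Phi)\zeta\rangle+W_\eps$. Regard $\eps$ as a variable, keeping the metrics and the $B^{(m)}$ fixed. Then $W_\eps$ is smooth in $\eps$, $W_0=0$, and $B^{(m)}$ first enters at order $\eps^{2m-1}$. The formula $H_\eps=\sum_x\int_0^1\zeta_x\cdot\pd_xH_\eps(s\zeta)\,ds$ splits $H_\eps$ into quasi-local terms $H_{\eps,x}$, whose derivatives in $(\eps,\Phi,\zeta)$ grow polynomially in $\zeta$. Minus the logarithm of the remaining integral is
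\begin{equation}\label{interp}
\tfrac12\log\det\sH(\Phi)+\sum_x\int_0^\eps\mu_{\eps'}\big(\pd_{\eps'}H_{\eps',x}+\pd_{\eps'}U_x\big)\,d\eps'.
\end{equation}
The first term is the sum of quasi-local densities in \eqref{s1}, by the resolvent formula for the logarithm and Lemma \ref{CT}. Terms containing derivatives of $U$ are $O(e^{-c/\eps'^2})$, by Lemma \ref{logconcave}(1). Taylor expand the others in $\eps'$ and apply repeatedly the identity
$$\mu(\zeta_xG)=\sum_z\sH(\Phi)^{-1}_{xz}\,\mu\big(\pd_zG-G\,\pd_z(W_{\eps'}+U)\big).$$
Each application lowers the degree of $G$ or produces a factor $\eps'$. After finitely many steps we obtain the usual Feynman expansion, with a remainder bounded by moments of $\zeta$. Odd orders vanish by parity, so $B^{(m)}$ contributes to \eqref{interp} only from order $\hbar^m$ on. Replacing torus propagators by those of $\Z^2$ costs $O(\hbar^\infty)$. Thus $|s'|\le C\hbar^{m_0}$.

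Next differentiate \eqref{interp} in $\Phi$ at fixed $\zeta$, in parallel frames. Lemma \ref{logconcave}(2) bounds the first four derivatives of $s'$ by $Ce^{-4\sqrt{|\mathbf y|}}$. Interpolation bounds the first two scaled derivatives by $C\hbar^{m_0/2}$, and the geometric mean of the two bounds gives the claim.
\end{proof}

\section{Perturbative Analysis}\label{S4}

We now solve $\cR_jS_j=S_{j+1}$ up to an error of high order in $\hbar$. The \emph{marginal part} of a density $F\in\fm^2$ is the symmetric tensor $h$ defined by
\begin{equation}\label{marg}
F(\phi)=\tfrac12\theta^2h_p(v,v)+O(\theta^3)\quad\text{for }\phi_x=\exp_p(\theta x_1v).
\end{equation}
The density of $\sK_j[g]$ has marginal part $g$, and $\cM h=\frac14\sum_{e\ni0}h(\nabla_e\phi,\nabla_e\phi)$ has marginal part $h$. Since $\cA_j$ reproduces affine functions, $\cL^0_j$ preserves marginal parts.

\begin{Lemma}\label{solver}
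Let $s_0,\dots,s_{N-1}$ be bounded densities on $\cD_8$ with spare decay. Then there are bounded densities $B_j$ and tensors $h_j$, linear in $s$ with a fixed loss of derivatives, such that $B_0$ is a potential and
$$\Sigma(\cL^0_jB_j+s_j)=\Sigma(B_{j+1}+\cM h_j).$$
If all $s_j\in\fm^2$, then $B_0=0$, $B_j\in\fm^2$, and $h_j$ is the marginal part of $s_j$.
\end{Lemma}

\begin{proof}
We treat the Taylor degrees at constant fields in turn.

\emph{Degree zero.} Solve $\ell^2f_j(p)+s_j(p)=f_{j+1}(p)$ backward from $f_N=0$, where $s_j(p)$ is the value at the constant field $p$. The solution is bounded. Including $f_j(\phi_0)$ in $B_j$, we may assume that $s_j$ vanishes at constants.

\emph{Degree one.} The linear part of $s_j$ is $\sum_z\alpha_z(\phi_0)\lambda_{\phi_0}(\phi_z)$, with $\alpha_z=\alpha_{-z}$. It has the same sum over the lattice as
$$\tfrac12\sum_z\big(\alpha_z(\phi_0)\lambda_{\phi_0}(\phi_z)+\alpha_z(\phi_z)\lambda_{\phi_z}(\phi_0)\big)\in\fm^2.$$
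So we may assume $s_j\in\fm^2$. Let $h_j$ be its marginal part, and subtract $\cM h_j$.

\emph{Degree two.} The quadratic part is now a form $\sum H_{ee'}(\phi_0)(\nabla_eu,\nabla_{e'}u)$ in $u=\lambda_{\phi_0}(\phi)$. By \eqref{marg} and the symmetries of the square, it vanishes on all affine $u$. On such forms the quadratic part of $\cL^0_j$ is the substitution $u\mapsto\cA_ju$, followed by summation over $\square$. It acts pointwise on $X$ and preserves the vanishing condition. Near any site, $\cA_ju$ is an affine function of slope $O(\ell^{-1})$ plus a term $O(\ell^{-2})$, by \eqref{Akernel}. So this operator has norm at most $C_0\ell^2\ell^{-3}$, and the forward recursion starting from $0$ has a bounded solution. Include it in $B_j$.

\emph{The rest.} The remaining source lies in $\fm^3$ by Lemma \ref{division}. The forward recursion starting from $0$ is bounded by Proposition \ref{PropCl}(3).
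\end{proof}

\begin{Lemma}\label{oneloop}
Up to a constant, $s^{(1)}$ lies in $\fm^2$, and its marginal part is
$$-\frac{\log\ell}{2\pi}\Ric(g_j)+I_j-\bar I_j.$$
The tensors $I_j$ and $(\bar I_j-I_{j+1})/\hbar$ are bounded Lipschitz functions of the admissible sequence, and $I_0$ does not depend on the sequence.
\end{Lemma}

\begin{proof}
In frames that are parallel along geodesics from $\Phi_0$, the matrix $\sH(\Phi)-\sH_j$ vanishes to second order at constant fields, by Proposition \ref{PropCl}(1). This gives the first claim.

Let $\Phi_y=\exp_p(\theta y_1v)$, and work modulo $O(\theta^3)$. The field $\exp_p(\theta x_1v/\ell)$ is critical for $A_j$ and has block means $\Phi$. So it equals $\bar\phi$, and $J^0$ does not contribute. In a parallel frame along the geodesic, the Hessians of $A_j$ and $\bar A_j$ are $\Omega_j+\ell^{-2}\theta^2\sV$ and $\Omega_{j+1}+\theta^2\bar\sV$, with convolution operators $\sV,\bar\sV$. The derivative of $b$ is $Q+\theta^2Q'$.

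To find the symbol $\sV(0)$, vary the field in a parallel direction $E$. The gradients $\nabla_e\phi$ change by $O(\theta^2)$, so $r_j\in\fm^3$ does not contribute. By the second variation formula, the Hessian of $\sigma(\phi_x,\phi_{x+z})$ in this direction is $-(\theta z_1/\ell)^2\langle R(E,v)v,E\rangle$. Since $-\frac12\sum_z\Omega_j(z)z_1^2=1$, we get $\tr\sV(0)=-\Ric(v,v)$. The same holds for $\bar\sV$. Define $I_j$ by
\begin{equation}\label{finitepart}
\int\frac{\tr\sV(P)}{\Omega_j(P)+\delta}\frac{d^2P}{4\pi^2}=-\frac{\Ric(v,v)}{4\pi}\log\frac1\delta+I_j(v,v)+o(1),\qquad\delta\downarrow0,
\end{equation}
and define $\bar I_j$ in the same way from $\bar\sV$ and $\Omega_{j+1}$. The tensors $\bar I_j$ and $I_{j+1}$ are the same smooth function of $r_{j+1}$ and a metric, evaluated at $g_j$ and at $g_{j+1}$. This gives the asserted bounds.

Now consider the quadratic form
$$\langle\xi,(\Omega_j+\delta+\ell^{-2}\theta^2\sV)\xi\rangle+|\Xi-(Q+\theta^2Q')\xi|^2.$$
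We compute the $\theta^2$-derivative of its log determinant per block in two ways. Eliminating $\Xi$ first gives the left side of \eqref{finitepart}. Eliminating $\xi$ first gives the derivative for the fluctuation Hessian plus that for the Schur complement. As $\delta\to0$, the former tends to the $\theta^2$-derivative of $\sum_{x\in\square}\tr(\log\sH(\Phi))_{xx}$, which is the marginal part of $s^{(1)}$. The Schur complement has symbol
$$\Omega_{j+1}+\ell^2\delta+O\big(\delta(|P|^2+\delta)\big)+\theta^2\big(\bar\sV+O(\delta)\big).$$
So it contributes $-\frac1{4\pi}\Ric(v,v)\log\frac1{\ell^2\delta}+\bar I_j(v,v)+o(1)$. Subtracting proves the lemma.
\end{proof}

\begin{Proposition}\label{approx}
There are an admissible sequence and regular actions $S^0_j$, with $R=0$, such that $S^0_0-\hbar^{-1}A_0$ is a potential of size $O(\hbar)$ in $C^2$ and
$$\cR_jS^0_j=S^0_{j+1}+\Sigma s_j',\qquad\tn{s_j'}\le C\hbar^{m_0/4}.$$
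\end{Proposition}

\begin{proof}
Fix an admissible sequence for the moment. By \eqref{classical} and Lemma \ref{loops}, the source in the equation for $B^{(1)}$ is $s^{(1)}$ minus the density of $\hbar^{-1}(\sK_{j+1}[g_{j+1}]-\sK_{j+1}[g_j])$. Include $-\cM I_j$ in $B^{(1)}_j$ for $j\ge1$, and determine the rest of $B^{(1)}$ by Lemma \ref{solver}. Then $B^{(1)}_j\in\fm^2$ and $B^{(1)}_0=0$. Determine $B^{(2)},\dots,B^{(m_0)}$ successively by the same lemma. Apart from the remainder in Lemma \ref{loops}, the error $\cR_jS^0_j-S^0_{j+1}$ is now $\hbar^{-1}\Sigma\cM\mathsf h_j$. By Lemma \ref{oneloop},
\begin{equation}\label{discreteRF}
\mathsf h_j=-(g_{j+1}-g_j)-2\tau\Ric(g_j)+\hbar I_0\delta_{j0}+\hbar^2\mathsf k_j,
\end{equation}
where $\mathsf k_j$ is a bounded Lipschitz function of the admissible sequence, with loss of derivatives.

The choice $g_j=g(t_j)+\hbar I_0$ for $j\ge1$ gives $\mathsf h_j=O(\hbar^2)$. Suppose that $\mathsf h_j=O(\hbar^{m+1})$ with $m\ge1$. Solve the linearized Ricci flow
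$$\pd_t\gamma=-2D\Ric_{g(t)}\gamma+\tau^{-1}\hbar^{-m}\mathsf h_j\quad\text{on }[t_j,t_{j+1}],\qquad\gamma(0)=0.$$
This is done by DeTurck's method \cite{DeT}. We have $-2D\Ric\,\gamma=\Delta_L\gamma-\mathcal L_{W(\gamma)}g$, where $\Delta_L$ is the Lichnerowicz Laplacian and $W(\gamma)=\dv\gamma-\frac12d\tr\gamma$. So we solve the parabolic equation with $\Delta_L$ for a tensor $\bar\gamma$, and put $\gamma=\bar\gamma+\mathcal L_Yg$ with $\pd_tY=-W(\bar\gamma)$. Both $\gamma$ and $\pd_t\gamma$ are bounded, with loss of derivatives. Adding $\hbar^m\gamma(t_j)$ to $g_j$ changes $\mathsf k_j$ by $O(\hbar^m)$, and so improves \eqref{discreteRF} to $\mathsf h_j=O(\hbar^{m+2})$. We stop after $m_0$ improvements.
\end{proof}

\section{Tuning the Potential}\label{S5}

From now on the metrics are those of Proposition \ref{approx}, and $\cL_j$ is taken at $S^0_j$ unless stated otherwise. We seek corrections $R_j$ that make the trajectory exact, with $R_0$ a potential.

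Let $\|F\|_p$ be the least constant such that, on $\cD$,
$$|F|\le\|F\|_p\,w^{30}D_p,\qquad\eps^k|\pd_{\mathbf z}F|\le\|F\|_p\,w^{31}D_p\,e^{-\sqrt{|\mathbf z|}}\quad(k=1,2).$$
Put $\|F\|^2=\int_X\|F\|_p^2\,d\vol(p)$. We integrate over $p$ because the tuning estimate is an $L^2$ estimate on $X$. Since $w\le C/\eps$, we have
\begin{equation}\label{normcomp}
c\|F\|\le\tn F\le C\eps^{-31-n}\|F\|.
\end{equation}

A \emph{coupling} $\ff=(f,h,\chi)$ consists of a function, a symmetric two-tensor and a one-form on $X$. Fix an even $s\in\{n+8,n+9\}$. Let $\|\ff\|$ be the norm of $H^s\times H^{s+2}\times H^{s+2}$, with each derivative multiplied by $\eps$. For a level $j$ field, put $v=a_j\lambda_{\phi_0}(\phi)$ and $\psi_x=\exp_{\phi_0}v_x$, where $x$ runs over the original lattice. Let $D_\mu\psi$ and $\Delta\psi$ be the images under $d\exp_{\phi_0}$ of the central difference and the lattice Laplacian of $v$. Define
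$$E_j\ff=\sum_x\Big(\ell^{-2j}f(\psi_x)+\frac1{2\hbar}\sum_\mu h(D_\mu\psi_x,D_\mu\psi_x)+\frac1\eps\chi(\Delta\psi_x)\Big),$$
where the sum is over the $\ell^{2j}$ sites nearest the origin. Then $E_0(f,0,0)=f(\phi_0)$. Put
$$[\ff]_p=\sup_{p'}\langle d(p,p')/\eps\rangle^{-n}\sum_{k\le6}\eps^k|\nabla^k\ff(p')|.$$
By \eqref{Akernel}, $E_j\ff$ and its first two scaled derivatives are bounded by $C_0[\ff]_pw^2D_p$, with spare decay. The Sobolev inequality on balls of radius $\eps$ gives $\int[\ff]_p^2\,d\vol(p)\le C\|\ff\|^2$.

\subsection{The Linearized Flow}

We compare $\cL_j$ with a Gaussian convolution. For $o\in X$ and $T_oX$-valued fields $v,u$, put
$$\tilde F(v)=\E\,F\big(\exp_o\eps(v+\zeta)\big),\qquad\cL^\flat F(u)=\sum_{x\in\square}\tilde F_x(\cA_ju),$$
where $\zeta$ has covariance $\sH_j^{-1}$. So that $F$ is defined, the expectation includes a smooth cutoff to $|\eps\zeta_z|\le\frac14$ for all $z$. This cutoff and its derivatives contribute $O(L^Ce^{-c/\hbar})$, which is $O(e^{-c/2\hbar})$ for small $T$. We omit such terms.

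\begin{Lemma}\label{comparison}
Let $S$ be regular, and let $F$ be as in Lemma \ref{smoothing}(2), not necessarily symmetric. Suppose that $w(\Phi)\le\bar w\le\hbar^{-1/20}$ and $d(\Phi_0,o)\le C\eps\bar w$. Write $\Phi\circ\pi_{M/4}=\exp_o(\eps u)$. Then $\cL_jF(\Phi)-\cL^\flat F(u)$ and its $u$-derivatives of order at most $10$, at sites $|\mathbf y|\le M/8$, are bounded by $C\hbar\bar w^3W'e^{-2\sqrt{|\mathbf y|}}$.
\end{Lemma}

\begin{proof}
By Lemma \ref{smoothing}(2), replacing $\Phi$ with $\Phi\circ\pi_{M/4}$ costs $O(\hbar^\infty e^{-\sqrt M})$. After this replacement $|u_y|\le C\bar w\min(\langle y\rangle,M)^3$. The support of $\mu_\Phi$ therefore lies in one normal chart, $\phi=\exp_o(\eps v)$. Up to a function of $u$, the exponent is
$$\tfrac12\langle v,\Omega_jv\rangle+\tfrac12|u-Qv|^2+W_*+U.$$
We claim that $\pd_{v_z}W_*$ is quasi-local and is $O(\hbar)$ times the cube of the size of $(1,u,v)$ near $z$. For $A_j$, $\sT$, $J$ and the volume density, this holds because $r_j\in\fm^3$ and normal coordinates produce no cubic terms in the action. For $B^{(1)}\in\fm^2$ it holds because the gradient is $O(\varrho)$. The remaining terms are $O(\hbar)$ by regularity. Derivatives in $u$, and one more derivative in $v$, obey the same bound. Split $W_*=\sum_zW_{*,z}$ as in the proof of Lemma \ref{loops}.

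Replace $W_*$ by $\theta W_*$, with $0\le\theta\le1$. Lemma \ref{logconcave} applies to each of these measures, in the variable $v-\cA_ju$. The $\theta$-derivative of the expectation of $F_x$ is $-\sum_z\operatorname{Cov}(F_x,W_{*,z})$. Its $u$-derivatives are cumulants that contain $F_x$ and one factor $W_{*,z}$, or a $u$-derivative of that factor. The gradient of this factor is $O(\hbar\bar w^3\langle z\rangle^9)$ in every $L^p$. Lemma \ref{logconcave}(2) now gives the stated bound. At $\theta=0$, removing $U$ costs $O(L^Ce^{-c/\hbar})$.
\end{proof}

Derivatives at sites $|\mathbf y|>M/8$ need no comparison, since there the spare decay supplies a factor $O(\hbar^\infty)$. Let $P_j=\exp(\frac12c_j\hbar\Delta_{g(t_j)})$, using the connection Laplacian on tensors.

\begin{Lemma}\label{couplings}
There are bounded constants $d_j,d_j'$ such that the operator
$$\sP_j(f,h,\chi)=\Big(\ell^2\big(P_jf+d_j\tr P_jh+d_j'\,\eps\dv P_j\chi\big),\;P_jh,\;P_j\chi\Big)$$
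satisfies $\|\cL_jE_j\ff-E_{j+1}\sP_j\ff\|\le C\hbar\|\ff\|$.
\end{Lemma}

\begin{proof}
We bound the $p$-seminorm by $C\hbar[\ff]_p$. Where $w>\hbar^{-1/20}$, each of the two terms is at most $C[\ff]_pw^2D_p$, by Lemma \ref{smoothing}(2), and $w^2\le\hbar w^{30}$.

Elsewhere we apply Lemma \ref{comparison} with $o=\Phi_0$. Transition maps between nearby normal charts, in the scaled variables, are affine isometries up to $\hbar$ times a cubic expression. So we may compute $E_j$ and $E_{j+1}$ in the single chart at $o$, at the cost of $C\hbar[\ff]_pw^5D_p$. In this chart $\psi/\eps=a_{j+1}u+Z$, where $Z=a_j\zeta$ is stationary. Each component of $Z$ satisfies
$$\E Z^2=c_j,\qquad\E ZD_\mu Z=0,\qquad\tfrac12\sum_\mu\E(D_\mu Z)^2=\ell^{-2j}d_j,\qquad\E Z\Delta Z=\ell^{-2j}d_j',$$
which defines $d_j$ and $d_j'$. Gaussian integration by parts now gives exactly $E_{j+1}\sP_j\ff$, with the flat heat operator in place of $P_j$. In scaled normal coordinates, $\hbar\Delta_{g(t_j)}$ differs from the flat Laplacian by an operator with coefficients $O(\hbar\langle v\rangle^2)$. By Duhamel's formula, replacing the flat heat operator by $P_j$ gives an error of the same size as before. All these estimates hold for two derivatives as well, with the decay supplied by \eqref{Akernel}.
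\end{proof}

\begin{Lemma}\label{contraction}
There are linear maps $\Pi_j$ from densities to couplings with
$$\|\Pi_jF\|\le C\|F\|,\qquad\|\cL_jF-E_{j+1}\Pi_jF\|\le\tfrac12\|F\|.$$
\end{Lemma}

\begin{proof}
For a coarse density $G$, define $\Loc G=(f,h,\chi)$ as follows. Let $f(p)$ be the value of $G$ at the constant field $p$, and put $G'=G-E_{j+1}(f,0,0)$. Let
$$h_p(v,v)=\pd_\theta^2G'\big(\exp_p\eps\theta y_1v\big)\big|_{\theta=0},\qquad\chi_p(v)=\tfrac14\pd_\theta G'\big(\exp_p\eps\theta|y|^2v\big)\big|_{\theta=0},$$
with the test fields composed with $\pi_{M/4}$. For a flat target, $\Loc E_{j+1}$ is the identity up to $O(\hbar^\infty)$. Put $\Pi_j=\Loc\cL_j$. By Lemma \ref{smoothing}(2), the first $s+2$ scaled derivatives of $\Pi_jF$ at $p$ are bounded by $C\|F\|_p$, which gives the first estimate. The same lemma gives $[\Pi_jF]_p\le C\|F\|_p$. We prove the second estimate for each $p$ separately, normalizing $\|F\|_p=1$.

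Suppose first that $w\ge w_0$, where $w_0$ is a large constant depending on $\ell$. By \eqref{wrec} and Lemma \ref{smoothing}(1), $|\cL_jF|\le C_0\ell^{2-30}w^{30}D_p$. By Lemma \ref{smoothing}(2), its derivatives are at most $Cw^{30.5}D_pe^{-\sqrt{|\mathbf y|}}$. The term $E_{j+1}\Pi_jF$ is bounded by $Cw^2D_p$. So the estimate holds in this region.

Now let $w\le w_0$. By Lemma \ref{comparison}, up to $O(\eps)$ we may replace $\cL_j$ with $\cL^\flat$, and $E_{j+1}$ and $\Loc$ with their flat versions in the chart at $o=\Phi_0$. For $1\le k\le12$ we have
\begin{equation}\label{Ftilde}
|\tilde F|\le C_0(\log\ell)^nw^{30}D_p,\qquad|\pd_{\mathbf z}\tilde F|\le C_0(\log\ell)^nw^{31}D_p\,e^{-\sqrt{|\mathbf z|}}.
\end{equation}
To see this, let the derivative at the farthest site act on $F$ and let the others act on the Gaussian density. The latter produce Hermite polynomials in the variables $(\sH_j\zeta)_z$, whose variances are at most $C_0$. The logarithms come from the variance of $\zeta$ in $D_p$. The field $v=\cA_ju$ has $w(v)\le1+C_0w(u)/\ell$.

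Let $\Psi=a_{j+1}u$, regarded as a smooth function of the level $j$ coordinate. Its $k$th derivatives are $O(\ell^{-k}w)$ for $k\geq1$. By \eqref{symbols}, $v=\Psi-n_j(0)\Delta\Psi$, where $\Delta$ has symbol $-\omega_j$ and $n_0=0$. If $w\le\ell$, we expand $\tilde F_x(v)$ about the constant field $\Psi(x)$, and expand $v_{x+z}$ in $z$. By the symmetries of the square, the first order terms cancel, and
$$\tilde F_x(v)=f(\Psi)+\tfrac12\sum_\mu h(\Psi)(\pd_\mu\Psi,\pd_\mu\Psi)+\chi(\Psi)(\Delta\Psi)+O\big(\ell^{-3}(\log\ell)^nw^3D_p\big).$$
The coefficients $f,h,\chi$ are sums of derivatives of $\tilde F$ at constant fields. They do not depend on $x$, and they are controlled by \eqref{Ftilde}. The average of $f(\Psi)$ over the original lattice sites in the cell of $x$ has an expansion of the same form. Absorbing the difference into $h,\chi$ and summing over $\square$, we obtain
$$\cL^\flat F=E_{j+1}\ff^\flat+\mathsf r,\qquad|\mathsf r|\le C_0\ell^{-1/2}w^{30}D_p.$$
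Differentiating the integral form of the Taylor remainder replaces factors of $v$ by the kernel \eqref{Akernel}, which carries the same powers of $\ell$. So the first six derivatives of $\mathsf r$ are at most $C_0\ell^{-1/2}w^{31}D_pe^{-2\sqrt{|\mathbf y|}}$. If $w\ge\ell$, the same bounds follow from \eqref{Ftilde} with no cancellation, since $\ell^2(w/\ell)^{30}$ and $\ell^2+w^2$ are at most $2\ell^{-1}w^{30}$. Finally,
$$(1-E_{j+1}\Loc)\cL^\flat F=(1-E_{j+1}\Loc)\mathsf r,$$
and the right side has $p$-seminorm at most $C_0\ell^{-1/2}\le\frac14$.
\end{proof}

\subsection{The Monotonicity Estimate}

Sequences indexed by $j$ are now measured in $\ell^2$.

\begin{Lemma}\label{tuning}
For $T$ small, the system
$$\ff_{j+1}=\sP_j\ff_j+\mathsf a_j\quad(0\le j<N),\qquad h_0=0,\quad\chi_0=0,$$
has a solution, linear in $\mathsf a$, with $\|\ff\|\le CN\|\mathsf a\|$.
\end{Lemma}

\begin{proof}
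Since $\hbar N\le CT$, a Neumann series shows that it suffices to prove this after changing the operators by $O(\hbar)$. Solve for $h$ and $\chi$ forward in $j$. The heat operators are contractions in norms that change by a factor $1+O(\hbar)$ from one step to the next, so these components have the required bound.

Let $\gamma_j$ be the bounded solution of $\ell^2\gamma_j=\ell^2d_j+\gamma_{j+1}$ with $\gamma_N=0$, and define $\gamma_j'$ likewise from $d_j'$. Replace $f_j$ with $f_j+\gamma_j\tr h_j+\gamma_j'\eps\dv\chi_j$. The operators $\tr$ and $\eps\dv$ commute with $P_j$ up to $O(\hbar)$. So the equation for $f$ decouples and becomes $f_{j+1}=\ell^2P_jf_j+a_j$.

Let $H_j$ be the operator on the fixed space $L^2(X,\vol_g)$ defined by the form $\hbar\int|df|^2_{g(t_j)}d\vol_g$. Because $\Ric\ge0$, the metrics $g(t)$ decrease, and therefore
\begin{equation}\label{mono}
H_j\le H_{j+1}.
\end{equation}
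Conjugation by $(d\vol_{g(t_j)}/d\vol_g)^{1/2}$ turns $-\hbar\Delta_{g(t_j)}$ into $H_j$ plus a smooth potential of size $O(\hbar)$. So we may replace $P_j$ with $e^{-c_jH_j/2}$.

Next choose a smooth nondecreasing function $\varpi(x)\le x$, equal to $x$ for $x\le16\pi$ and constant for large $x$. Put $\Gamma_j=-\frac12\sum_{i\ge j}(c_i-c_\infty)$, which is bounded by \eqref{cj}. Multiply $f_j$ by $(1+H_j)^{s/2}e^{\Gamma_j\varpi(H_j)}$. Replacing $H_{j+1}$ with $H_j$ in this multiplier gives a relative error $O(\hbar)$. This follows from elliptic estimates for the first factor, and for the second from the fact that it is a smooth function of the resolvent. We are reduced to finding a right inverse, on $L^2$, of
$$(\mathsf Df)_j=f_{j+1}-\mathsf B_jf_j,\qquad\mathsf B_j=\beta_j(H_j).$$
Here $\beta_j(x)=\ell^{2-x/4\pi}$ for $x\le16\pi$, and $0\le\beta_j(x)\le\ell^{-2}$ for $x\geq16\pi$.

By duality it suffices to prove $\|\mathsf w\|\le CN\|\mathsf e\|$, where $\mathsf e=\mathsf D^*\mathsf w$. Explicitly,
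$$\mathsf e_j=\mathsf w_{j-1}-\mathsf B_j\mathsf w_j\quad(0\le j\le N),\qquad\mathsf w_{-1}=\mathsf w_N=0.$$
Put $Y_j=(1+H_j)^{-1}-(1+8\pi)^{-1}$. By \eqref{mono}, $Y_{j-1}\ge Y_j$. Both $Y_j$ and $\mathsf B_j-1$ are functions of $H_j$ that change sign simply at $8\pi$ and are bounded away from zero elsewhere. Hence
$$Y_j(\mathsf B_j^2-1)\ge cY_j^2,\qquad(\mathsf B_j-1)^2\le CY_j^2.$$
We have
$$\langle\mathsf w_{j-1},Y_{j-1}\mathsf w_{j-1}\rangle\ge\langle\mathsf w_{j-1},Y_j\mathsf w_{j-1}\rangle=\langle\mathsf w_j,Y_j\mathsf B_j^2\mathsf w_j\rangle+2\langle\mathsf e_j,Y_j\mathsf B_j\mathsf w_j\rangle+\langle\mathsf e_j,Y_j\mathsf e_j\rangle.$$
Sum over $j$ and subtract $\sum_j\langle\mathsf w_j,Y_j\mathsf w_j\rangle$ from both sides. This gives
$$c\|Y\mathsf w\|^2\le C\|\mathsf e\|\,\|Y\mathsf w\|+\|\mathsf e\|^2,$$
so $\|Y\mathsf w\|\le C\|\mathsf e\|$. The differences $\mathsf w_{j-1}-\mathsf w_j=\mathsf e_j+(\mathsf B_j-1)\mathsf w_j$ then have norm at most $C\|\mathsf e\|$. Since $\mathsf w_N=0$, summing them gives $\|\mathsf w\|\le CN\|\mathsf e\|$.
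\end{proof}

\begin{Proposition}\label{exact}
There are regular actions $S_j=S^0_j+\Sigma R_j$, with $\tn{R_j}\le\hbar^2$, such that $\cR_jS_j=S_{j+1}$ on $\cD$ for $0\le j<N$. Moreover $S_0$ is the action in \eqref{model} for a potential $V$ with $\|V\|_{C^2}\le C\hbar$.
\end{Proposition}

\begin{proof}
Consider first the linear equation $R_{j+1}=\cL_jR_j+s_j$. It is solved by $R_j=E_j\ff_j+F_j$ provided that
\begin{align*}
\ff_{j+1}&=\sP_j\ff_j+\Pi_jF_j,\\
F_{j+1}&=(\cL_j-E_{j+1}\Pi_j)F_j+(\cL_jE_j-E_{j+1}\sP_j)\ff_j+s_j.
\end{align*}
We impose $F_0=0$, $h_0=0$ and $\chi_0=0$, so that $R_0$ is a potential. Lemma \ref{tuning} solves the first equation with $\|\ff\|\le CN\|F\|$. By Lemmas \ref{couplings} and \ref{contraction}, the second has a solution with $\|F\|\le C\hbar\|\ff\|+2\|s\|$. Since $C\hbar N\le\frac12$ for small $T$, the system has a solution linear in $s$. By \eqref{normcomp} and the Sobolev inequality,
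$$\max_j\tn{R_j}\le\hbar^{-m_1}\max_j\tn{s_j}$$
for small $\hbar$, where $m_1\geq1$ depends only on $n$.

The exact equation is the linear one with source
$$s_j=s_j'+\int_0^1\big(\cL_j^{\theta R_j}-\cL_j\big)R_j\,d\theta.$$
By Lemma \ref{smoothing}(3), on the ball $\max_j\tn{R_j}\le\hbar^{m_1+1}$ the last term is a map vanishing at $0$ with Lipschitz constant $C\hbar^{m_1+1}$. Take $m_0=8m_1+8$, so that $\tn{s_j'}\le C\hbar^{2m_1+2}$. The contraction principle then gives a solution in this ball. Finally, $\|R_0\|_{C^2}\le\eps^{-2}\tn{R_0}\le\hbar$.
\end{proof}

\section{Global Analysis}\label{S6}

\subsection{Absence of Large Fields}

Let $\Pb$ be the joint law of $(\phi^0,\dots,\phi^N)$ given by \eqref{model} and \eqref{block}, with $V$ as in Proposition \ref{exact}. Let $\cG_j$ be the event that for all $i<j$ and at all sites,
$$\phi^{i+1}\in\cD,\qquad d\big(\phi^i,\bar\phi(\phi^{i+1})\big)\le\tfrac18,\qquad|\eps\eta^i|\le c_0/\kappa.$$
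On $\cG_j$ the barriers $U$ vanish. By Proposition \ref{exact}, for $j\geq1$ the restriction of the law of $(\phi^0,\dots,\phi^j)$ to $\cG_j$ is therefore proportional to that of
\begin{equation}\label{chain}
1_\cD(\phi^j)\,e^{-S_j(\phi^j)}\,d\vol_{g_j}(\phi^j)\prod_{i<j}\mu_{\phi^{i+1}}(d\phi^i),
\end{equation}
where the kernels are formed from the exact actions $S_i$. Call a probability \emph{negligible} if it is at most $C^NL^Ce^{-c/\hbar}$. For $T$ small this is at most $e^{-c/2\hbar}$. By Lemma \ref{smoothing}(1), for every $\phi^j\in\cD$ the downward chain in \eqref{chain} leaves $\cG_j$ with negligible probability. It remains to show that the true measure does not put its mass elsewhere.

\begin{Lemma}\label{large}
The complement of $\cG_N$ has negligible probability under $\Pb$.
\end{Lemma}

\begin{proof}
Choose $\delta=c_0/\ell$ so small that, if $\phi^j\in\cD_\delta$ and all $|\eps\eta^j_y|\le\delta$, then the conditions above hold for $i=j$. The bound on $\eta^j$ fails with negligible probability. So it suffices to show, for each $j$, that $\cG_j\cap\{\phi^j\notin\cD_\delta\}$ is negligible.

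Regard the fields and the vectors $\eta$ as taking values in the ambient space. On $\cG_j$, \eqref{block} gives
$$\phi^{i+1}_y=(Q\phi^i)_y+\eps\eta^i_y+\mathsf d^i_y,\qquad|\mathsf d^i_y|\le C\kappa\big(\varrho_{\ell y}(\phi^i)^2+\hbar|\eta_y^i|^2\big),$$
where $C$ does not depend on $\kappa$. Iterating,
\begin{equation}\label{three}
\phi^j=Q^j\phi^0+\eps\sum_{i<j}Q^{j-1-i}\eta^i+\sum_{i<j}Q^{j-1-i}\mathsf d^i.
\end{equation}
For $k\ge1$ the operator $Q^k$ is $Q$ with $\ell$ replaced by $\ell^k$. So its kernel is bounded by $C_0\ell^{-2k}\langle x/\ell^k-y\rangle^{-3}$.

For the first term we use Gaussian domination \cite{FSS}. On a torus of even side, and for any single-site measure, it states that
$$\E\exp\sum_{e=(x,x')}\theta_e\cdot(\phi^0_{x'}-\phi^0_x)\le\exp\Big(\frac\hbar2\sum_e|\theta_e|^2\Big).$$
The difference of $Q^j\phi^0$ at neighboring sites is a sum of this kind with $\sum|\theta_e|^2\le C$. So it exceeds $\delta/8$ with negligible probability. The second term of \eqref{three} is a martingale with conditionally Gaussian increments and total variance at most $C\hbar$. So it exceeds $\delta/8$ with negligible probability.

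For the third term, fix a level $j$ site $y$ and put
$$\Gamma_i=\sum_x\ell^{2(i-j)}\langle x\ell^{i-j}-y\rangle^{-3}\varrho_x(\phi^i)^2.$$
Under the downward chain, $\Gamma_j\le C$. By Proposition \ref{PropCl}(2),
$$\Gamma_i\le\tfrac12\Gamma_{i+1}+C\hbar\,\mathrm{av}|\zeta^i|^2,$$
where $\mathrm{av}$ is a deterministic weighted average over sites, and $C$ is again independent of $\kappa$. Jensen's inequality and Lemma \ref{smoothing}(1), applied successively at each level, give $\E\exp(c\sum_i\mathrm{av}|\zeta^i|^2)\le C^N$. Thus $\hbar\sum_i\mathrm{av}|\zeta^i|^2\le1$, and so $\sum_i\Gamma_i\le C$, except with negligible probability. This is uniform in $\phi^j\in\cD$. By \eqref{chain} it therefore also holds under $\Pb$ on $\cG_j$. The same exponential moment argument, applied directly under $\Pb$, bounds the terms $\hbar|\eta^i|^2$. Hence the third term of \eqref{three} is at most $C\kappa\le\delta/8$.

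Outside negligible events, neighboring values of $\phi^j$ thus differ by at most $5\delta/8$ in the ambient space, and so $\phi^j\in\cD_\delta$.
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{Main2}]
For $j\ge1$, both $\Pb$ and the normalization of \eqref{chain} give $\cG_j$ probability $1-O(e^{-c/\hbar})$, and they are proportional on $\cG_j$. So they are within $O(e^{-c/\hbar})$ in total variation. For $j=0$ we use $\cG_1\subset\{\phi^0\in\cD\}$.

By Proposition \ref{PropCl}(4) and regularity, $S_j$ differs from $\hbar^{-1}\sK_j[g_j]$ by at most $C\sum_x(\hbar^{-1}\varrho_x^3+\varrho_x^2+\hbar)$. Since $g_j-g(t_j)=O(\hbar)$, replacing $g_j$ with $g(t_j)$ in $\sK_j$ and in the volume costs no more. Finally, $\varrho^2\le\hbar+\hbar^{-1}\varrho^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
We may work under the normalization of \eqref{chain} with $j=N$. Consider first $\phi^N$, which lives on a torus of side $M$. Up to a small multiple of $\sum_e|\nabla_e\phi|^2$, the action $A_N$ equals $\frac12\langle\phi,\Omega_N\phi\rangle$ computed in the ambient space. Since $\Omega_N\ge c_0\omega$, we get
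$$S_N\ge c\hbar^{-1}\sum_e|\nabla_e\phi|^2-CM^2.$$
Fields within $\eps$ of a constant contribute at least $(c\eps)^{nM^2}$ to the partition function. So all $|\nabla_e\phi^N|\le\eps M^2$ with probability tending to one, and we restrict to this event. Write $o=\phi^N_0$ and $\phi^N=\exp_o(\eps u)$. The density of $(o,u)$ is then
$$\exp\big(-\tfrac12\langle u,\Omega_Nu\rangle+O(\eps M^8)\big)\,d\vol_{g_N}(o)\,du,$$
and $\eps M^8\to0$. Therefore the law of $o$ converges to the normalized volume of $g(T)$, and all values of $\phi^N$ are within $O(\eps M^3)$ of $o$.

For a site $x$ of the original lattice, let $\psi^j(x)\in X$ be the interpolation of $\phi^j$ used to define $E_j$, taken in the chart of the level $j$ block containing $x$. Then $\psi^0(x)=\phi^0_x$. Let $w_j$ be the weight $w$ of $\phi^j$ at that block. By \eqref{wrec}, for every $p$,
$$\|w_j\|_{L^p}\le C_p\big(1+2^{j-N}M^2\big),\qquad\|d(\psi^j(x),\psi^{j+1}(x))\|_{L^p}\le C_p\eps\|w_{j+1}\|_{L^p}.$$
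So the top $\log^2(1/\hbar)$ levels move $\psi^j(x)$ by $o(1)$, and below them all moments of $w_j$ are bounded.

Let $f$ be a fixed smooth function on $X$. Apply Lemma \ref{comparison} to the observable $f(\psi^j(x))-f(o')$, with the chart centered at the value $o'$ of $\phi^{j+1}$ on the block containing $x$. The scaled gradient of this observable is $O(\eps)$. As in the proof of Lemma \ref{couplings}, we obtain
$$\E\big[f(\psi^j(x))\,\big|\,\phi^{j+1}\big]=\Big(f+\tfrac12c_j\hbar\,\Delta_{g(t_j)}f\Big)\big(\psi^{j+1}(x)\big)+O(\eps^3w_{j+1}^{30}).$$
For $w_{j+1}>\hbar^{-1/20}$ this bound is trivial. By \eqref{cj}, $\frac12c_j\hbar=\tau+O(\hbar\ell^{-2j})$, and the errors sum to $O(\eps)$. So the processes $t_j\mapsto\psi^j(x_a)$ are tight, and each limit is continuous and solves the martingale problem for a Brownian motion of the Ricci flow.

It remains to determine the joint law. If $\ell^j\ge|x_a-x_b|$, then $\psi^j(x_a)$ and $\psi^j(x_b)$ are within $C\eps w_j$ of each other. So the limiting paths coincide for $t\ge t_{ab}$. If $\ell^j<|x_a-x_b|$, then Lemma \ref{logconcave}(2) bounds the conditional covariance of smooth functions of the two points by
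$$C\hbar\exp\big(-c\sqrt{|x_a-x_b|/\ell^j}\,\big).$$
The sum over these $j$ is $O(\hbar)$, so the cross variation of the limits vanishes for $t<t_{ab}$. Between consecutive branching times, the distinct paths therefore solve the martingale problem for a product of diffusions. This problem is well posed \cite{SV}, which identifies the limit.
\end{proof}

\appendix

\section{Log-Concave Measures}

The first lemma is the Combes--Thomas argument \cite{CoT}. The second is a form of the Helffer--Sj\"ostrand estimate \cite{HS}. We include proofs because our weights and barriers are not the standard ones.

\begin{Lemma}\label{CT}
Let $H$ be a symmetric matrix indexed by lattice sites, with $H\ge c$ and $|H_{xz}|\le Ce^{-c_0\sqrt{|x-z|}}$. For $a$ small and any $x_0$, put
$$\vartheta(x)=\exp\min\big(a|x-x_0|,\tfrac12c_0\sqrt{|x-x_0|}\big).$$
Then $\langle v,\vartheta^{\pm1}H\vartheta^{\mp1}v\rangle\ge\frac c2|v|^2$. Consequently $|H^{-1}_{xz}|\le C'e^{-c_0\sqrt{|x-z|}/2}$. If $\dot J=-H_tJ$ with $J_0=1$ and every $H_t$ as above, then $|J_t(x,z)|\le C'e^{-ct/2}e^{-c_0\sqrt{|x-z|}/2}$.
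\end{Lemma}

\begin{proof}
The exponent of $\vartheta$ is an increasing subadditive function of the distance. By Schur's test and dominated convergence, $\|\vartheta^{\pm1}H\vartheta^{\mp1}-H\|\to0$ as $a\to0$. The consequences follow by conjugating with $\vartheta$.
\end{proof}

\begin{Lemma}\label{logconcave}
Let $\mu$ be proportional to $e^{-H(\zeta)-\sum_xU_x}d\zeta$, where $U_x=u_*(d_x(\eps\zeta_x))$ and $d_x$ is $C^2$-close to $|\cdot|^2$. Suppose that $|\pd_xH(0)|\le C$, and that on the support of $\mu$ the Hessian of $H$ is as in Lemma \ref{CT}.
\begin{enumerate}
\item We have $\mu(e^{c|\zeta_x|^2})\le C$. Every derivative $u_*^{(k)}(d_x(\eps\zeta_x))$ has $L^p$ norms $O(e^{-c/\eps^2})$.
\item Suppose $\|\pd_zG_a\|_{L^p}\le C_pK_ae^{-c_0\sqrt{|z-x_a|}}$ for all $p$, where $1\le a\le k$ and $k\ge2$. Then the centered moments of $G_a/K_a$ are bounded, and the joint cumulant of the $G_a$ is at most $C\prod_aK_a\,e^{-c_0'\sqrt D}$. Here $D$ is the diameter of $\{x_a\}$, and $c_0'$ depends only on $c_0$ and $k$.
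\end{enumerate}
\end{Lemma}

\begin{proof}
Integration by parts gives
$$\mu\Big(\sum_x\vartheta(x)^{-2}\zeta_x\cdot\pd_x(H+U_x)\Big)=n\sum_x\vartheta(x)^{-2}.$$
We have $\zeta_x\cdot\pd_xU_x\ge0$, and $\pd H(\zeta)-\pd H(0)$ is an averaged Hessian applied to $\zeta$. Lemma \ref{CT} therefore yields $\mu(|\zeta_{x_0}|^2)\le C$. The measure is uniformly log-concave. So the Bakry--\'Emery criterion \cite{BGL} gives Gaussian concentration and the Poincar\'e inequality in every $L^p$, $p\ge2$.

Where $U_x$ is large, $\zeta_x\cdot\pd_xU_x\ge cU_x^2$. Integrating by parts against $U_x^p\zeta_x$ gives $\mu(U_x^{p+2})\le C+C\eps^{-2}\mu(U_x^p)$. So the moments of $U_x$ are polynomial in $1/\eps$. The derivatives of $u_*$ are bounded by powers of $1+U_x$ and vanish for $|\eps\zeta_x|\le\frac1{10}$. H\"older's inequality completes (1).

For (2), let $\zeta(t)$ be the Langevin diffusion for $\mu$, which never reaches the barrier. In the stationary state,
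$$\operatorname{Cov}(G,G')=\int_0^\infty\E\big\langle J_t\,\pd G(\zeta(0)),\,\pd G'(\zeta(t))\big\rangle\,dt,$$
where $J_t$ is the derivative of the flow. The barrier adds a nonnegative block diagonal term to the Hessian, which commutes with $\vartheta$. So the bound on $J_t$ in Lemma \ref{CT} holds, and
$$|\operatorname{Cov}(G,G')|\le C\sum_{x,z}e^{-c_0\sqrt{|x-z|}/2}\,\|\pd_xG\|_{L^2}\|\pd_zG'\|_{L^2}.$$
Center the $G_a$, and split the sites $x_a$ into two groups at distance at least $D/k$ from each other. The cumulant would vanish if the groups were independent. It is therefore a sum of products of moments, each containing the covariance of a product from one group with a product from the other. The last bound and the Poincar\'e inequality finish the proof.
\end{proof}

\section{The Division Lemma}\label{AppB}

\begin{proof}[Proof of Lemma \ref{division}]
Put $F_r(\phi)=F(\phi\circ\pi_r)-F(\phi\circ\pi_{r-1})$. Since $F$ vanishes at constant fields, $F=\sum_{r\ge1}F_r$. The two fields in $F_r$ agree on $[-r+1,r-1]^2$, and elsewhere they are within distance $2a$. For $\kappa$ small, the sitewise geodesic between them stays in $\cD_{2a}$. Integrating along it shows that $F_r$ has $C^{k+d}$ norm at most $C_0r^{C_0}e^{-2\sqrt r}$ times the bound on the first $k+d+1$ derivatives of $F$.

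The function $F_r$ depends only on the field in $[-r,r]^2$, and it vanishes to order $d$ at constant fields. Let $\rho^2$ be the sum of $|\nabla_e\phi|^2$ over the edges of this box. Split $F_r$ by a smooth cutoff at $\rho\sim r^{-2}$. Where $\rho\le2r^{-2}$, the field lies in one normal chart at $\phi_0$, and the coordinates $\lambda_{\phi_0}(\phi_z)$ are combinations of the $\nabla_e\phi$ with smooth coefficients. There Taylor's formula with integral remainder gives the factorization. Where $\rho\ge r^{-2}$, multiply $d$ times by $1=\rho^{-2}\sum_e\langle\nabla_e\phi,\nabla_e\phi\rangle$, absorbing one of the two gradients into the coefficient each time. In both regions the coefficients are bounded in $C^k$ by $C_0r^{C_0}e^{-2\sqrt r}$ times the bound on $F$, and they involve only sites and edges of the box. Summing over $r$ proves the lemma.
\end{proof}

\end{document}
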